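\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amssymb,hyperref}
\newcommand\PP{\mathbb{P}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\Ad{\mathbf{A}}
\newcommand\OO{\mathcal{O}}
\newcommand\cE{\mathcal{E}}
\newcommand\cF{\mathcal{F}}
\newcommand\cG{\mathcal{G}}
\newcommand\cH{\mathcal{H}}
\newcommand\cI{\mathcal{I}}
\newcommand\cM{\mathcal{M}}
\newcommand\cN{\mathcal{N}}
\newcommand\cP{\mathcal{P}}
\newcommand\cT{\mathcal{T}}
\newcommand\fB{\mathfrak{B}}
\newcommand\fp{\mathfrak{p}}
\newcommand\fa{\mathfrak{a}}
\newcommand\Kb{\overline{K}}
\newcommand\tG{\widetilde{\Gamma}}
\newcommand\eps{\varepsilon}
\newcommand\sHom{\mathcal{H}om}
\DeclareMathOperator\Pic{Pic}
\DeclareMathOperator\vol{vol}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\End{End}
\DeclareMathOperator\Gal{Gal}
\DeclareMathOperator\Tr{Tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
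\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\setcounter{tocdepth}{1}
\title{Counting rational points on Fano threefolds via quaternion orders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Manin's conjecture predicts essentially linear growth for the number of rational points of bounded anticanonical height on a Fano variety. We prove the upper bound $O(B^{1+\eps})$, over every number field, for all smooth Fano threefolds of Picard rank one that are geometrically divisors of multidegree $(1,1,1,1)$ in $(\PP^1)^4$. These threefolds have index one, finite automorphism groups, and no fibration over the ground field.

The proof identifies rational points with ideal classes of a quaternion order on a curve of genus one.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

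Let $X$ be a smooth Fano variety of Picard rank $\rho$ over a number field $K$, and let $H$ be an anticanonical height. For $U\subset X(K)$, put
\[
N_{U,H}(B):=|\{x\in U\mid H(x)\le B\}|.
\]
Manin's conjecture \cite{FMT,BM,Pey} asserts that $N_{U,H}(B)\sim cB(\log B)^{\rho-1}$ for a suitable $U$ with thin complement. Even its consequence
\begin{equation}\label{eq:linear}
N_{U,H}(B)\ll_\eps B^{1+\eps},
\end{equation}
the \emph{linear growth conjecture}, is open for most Fano threefolds.

In low dimension and without a large group action, proofs of \eqref{eq:linear} usually rely on divisor classes defined over $K$. These provide either coordinates on a universal torsor or fibrations. Here we treat a family of threefolds whose only divisor classes over $K$ are the multiples of the canonical class.

\subsection{Background}
Derenthal and Frei \cite{DF} adapted the universal torsor method to split singular del Pezzo surfaces over imaginary quadratic fields. It was carried to arbitrary number fields in \cite{FP}, and now covers the smooth split quintic surface \cite{BD}. Conic bundles give the right order of magnitude for quartic del Pezzo surfaces over $\QQ$ containing a conic \cite{BS}. In Picard rank one, the classical results concern flag varieties \cite{FMT} and complete intersections of large dimension \cite{Bir}.

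For Fano threefolds, Manin \cite{Man} proved linear lower bounds after a field extension, and Tanimoto \cite{Tan} proved general upper bounds with larger exponents. Sharp results are known for certain spherical threefolds \cite{BBDG} and for certain conic and quadric bundles \cite{LB,BBH}. See also \cite{BV} for recent progress on biprojective hypersurfaces.

Kuznetsov and Prokhorov \cite{KP} study the six families of geometrically rational Fano threefolds that have Picard rank one but larger geometric Picard rank. A threefold is \emph{of type $(1,1,1,1)$} if it becomes a smooth divisor of that multidegree in $(\PP^1)^4$ over $\Kb$. It then has index one and degree $24$. They show that such a threefold of Picard rank one is unirational once it has a rational point, and they conjecture that it is never rational \cite[Theorem~1.2, Conjecture~1.3]{KP}.

\subsection{Results}

\begin{theorem}\label{thm:main}
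Let $X$ be a smooth Fano threefold of type $(1,1,1,1)$ and of Picard rank one over a number field $K$. For every anticanonical height $H$ and every $\eps>0$, we have
\[
N_{X(K),H}(B)\ll B^{1+\eps}.
\]
\end{theorem}

No exceptional set has to be removed. By comparison, the ambient form of $(\PP^1)^4$ contains about $B^2$ points of height at most $B$ if it contains one. We know of no published proof of \eqref{eq:linear} for a smooth Fano threefold of index one and Picard rank one with finite automorphism group.

Smooth hyperplane sections of the Weil restriction of $\PP^1$ from a quartic field are examples. Here is an explicit case.

\begin{corollary}\label{cor:norm}
Let $L/K$ be a quartic extension of number fields, and let $H_L$ be the Weil height on $L$, relative to $L$. Let $a\in K$ and $b\in L^\times$ with $a^3\ne27N_{L/K}(b)$. Then
\[
|\{z\in L\mid N_{L/K}(z)+\Tr_{L/K}(bz)+a=0,\ H_L(z)\le B\}|\ll B^{1+\eps}.
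\]
\end{corollary}

Theorem~\ref{thm:main} falls short of Manin's conjecture for $X$. We prove neither an asymptotic formula nor a matching lower bound.

\subsection{Techniques and plan of the paper}
Section~\ref{sec:lattice} collects the geometry of numbers that we need.

In Section~\ref{sec:passage}, we identify $X_{\Kb}$ with a moduli space of parabolic bundles on a curve $\Gamma$ of genus one. This space was described by Boozer \cite{Boo}. Our determination of its isomorphisms is in the spirit of \cite{FJ,AFKM}. Galois descent then turns points of $X(K)$ into ideal classes of an order $\Lambda$ in a quaternion algebra over $K(\Gamma)$. Since the Picard rank is one, this is a division algebra.

As in Minkowski's proof of the finiteness of the class number, we represent each class by an integral ideal of small norm. The norm is now a divisor $g$ on $\Gamma$, and we may trade its degree $n$ against its height $T$. A point of height $B$ has a representative with $T\approx B^{1/(2n-3)}$. There are about $T^n$ such divisors, and each is the norm of about $B^{1/2}$ relevant ideals. The resulting exponent tends to $1$ as $n\to\infty$. The passage to divisors of large degree resembles Salberger's method for zero-cycles on conic bundles \cite{Sal}.

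We cannot choose $g$ to be generic. It may be reducible or non-reduced, and it may define a very singular order. Section~\ref{sec:densities} provides bounds for local densities that are uniform in $g$. It uses the link between jet schemes and pushforward measures developed in \cite{AA,CGH,GHS}. In Section~\ref{sec:first}, we count ideals of given norm by an adelic packing argument. Section~\ref{sec:reduction} shows that the ideals coming from shortest vectors satisfy the hypotheses of that count. The sum over norms is carried out in Section~\ref{sec:second}.

\subsection{Notation}
We put $d:=[K:\QQ]$. Absolute values $|\cdot|_v$ are normalized by Haar measure, heights are relative to $K$, and $q_v$ is the norm of a finite place $v$. Varieties, morphisms and vector bundles are spread out over a ring of $S$-integers. Places outside $S$ are called \emph{good}, and $S$ is enlarged finitely many times.

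We assume $B\ge3$. Implied constants may depend on $X$, $K$, $H$, $\eps$, the integers $m$ and $J$ below, and the chosen models and metrics. The letter $C$ denotes constants of the same kind that do not depend on $\eps$. Its value may change from line to line.

For the projection $p:Y\times\Gamma\to Y$, we write $\lambda(\cG):=\det Rp_*\cG$ and $\langle a,b\rangle:=p_*(a\cdot b)$. Identities between divisor classes are understood in $\Pic(Y)\otimes\QQ$.

\section{Lattice points and heights}\label{sec:lattice}

An \emph{adelic space} is a $K$-vector space $V$ of finite dimension $r$ with a unit ball $\fB_v\subset V\otimes K_v$ at each place. The balls come from an $\OO_K$-lattice at the finite places and are Hermitian at the infinite ones. They define norms with $\|au\|_v=|a|_v\|u\|_v$, and a height $H(u):=\prod_v\|u\|_v$.

Let $\vol(V)$ be the Tamagawa measure of $\fB:=\prod_v\fB_v$. Let $\mu_{\min}(V)$ be the least height of a nonzero vector. Let $\mu_{\max}(V)$ be the least $R$ such that $V$ has a basis of vectors of height at most $R$.

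\begin{lemma}\label{lem:gon}
With implied constants depending only on $K$ and $r$:
\begin{enumerate}
\item $\mu_{\min}(V)^r\ll\vol(V)^{-1}\ll\mu_{\min}(V)\mu_{\max}(V)^{r-1}$;
\item $\mu_{\max}(V)\mu_{\min}(V^\vee)\ll1$;
\item if $R\ge\max\{1,\mu_{\max}(V)\}$, then $|V\cap\fB|\ll R^r\vol(V)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By finiteness of the class number and the unit theorem, a vector of height $h$ has a nonzero multiple in the lattice of Euclidean length $\ll h^{1/d}$. Conversely, a lattice vector of length $\ell$ has height $\ll\ell^d$. Viewed over $\ZZ$, the lattice therefore has its first $d$ minima $\asymp\mu_{\min}^{1/d}$ and its last minimum $\asymp\mu_{\max}^{1/d}$.

Now (1) is Minkowski's second theorem and (2) is Mahler's transference theorem. For (3), attach to each lattice point a fundamental domain of diameter $\ll R^{1/d}$ and compare volumes.
\end{proof}

We give every vector bundle $V$ on a projective $K$-scheme $Y$ an adelic metric. Then $\vol(V_y)\asymp H_{\det V}(y)$ for $y\in Y(K)$. A morphism of vector bundles increases $v$-adic norms by at most a constant factor, which is $1$ for good $v$.

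For a closed subscheme $\Sigma\subset Y$, let $\delta_v\le1$ be the $v$-adic distance to $\Sigma$, defined by generators of its ideal. For an ample height $H$ and $y\in Y(K)\smallsetminus\Sigma$, the product formula gives
\begin{equation}\label{eq:liouville}
\prod_v\delta_v(y)\gg H(y)^{-C}.
\end{equation}

\begin{lemma}\label{lem:kernel}
Let $0\to\OO_Y\to V\to W\to\OO_Y^s\to0$ be an exact sequence of vector bundles, and let $y\in Y(K)$. If $R\ge\max\{1,\mu_{\max}(W_y)\}$, then $\mu_{\max}(V_y)\ll R^{s+1}$.
\end{lemma}

\begin{proof}
Take a basis of $W_y$ consisting of lattice vectors of length $\ll R^{1/d}$. Their images in $K^s$ have bounded denominators and length $\ll R^{1/d}$, and $s$ of them are independent. Cramer's rule gives a basis of the kernel $V_y/K$ with bounded denominators and length $\ll R^{(s+1)/d}$. Lift it to $V_y$, reduce the lifts modulo $\OO_K\cdot1$, and adjoin $1$.
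\end{proof}

\section{Passage to a quaternion order}\label{sec:passage}

We first work over $\Kb$. Let $\Gamma$ be a curve of genus one, let $D=p_1+p_2+p_3$ be a reduced divisor, and let $\xi$ be a line bundle of degree one. Let $\kappa:\tG\to\Gamma$ be the square root stack along $D$. Its stacky points $\tilde p_i$ satisfy $2\tilde p_i=\kappa^*p_i$, and $\omega_{\tG}\cong\OO(\tilde D)$ with $\tilde D:=\sum\tilde p_i$.

A rank two bundle on $\tG$ is \emph{balanced} if both characters of $\mu_2$ occur at each $\tilde p_i$. Such a bundle $E$ is the same as a parabolic bundle with weights $0$ and $\frac12$. That is, it is the bundle $\kappa_*E$ together with a line $\ell_i$ in its fibre at each $p_i$.

Let $M=M(\Gamma,D,\xi)$ be the moduli space of stable balanced bundles with $\det\kappa_*E\cong\xi$. Their slope is $\frac54$, while line bundles have degree in $\frac12\ZZ$. So semistability implies stability, and $M$ is a smooth projective threefold. It carries a universal bundle $\cE$.

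\begin{prop}\label{prop:passage}
Let $X$ be as in Theorem~\ref{thm:main}, and let $x_0\in X(K)$. There are a pair $(\Gamma,D)$ defined over $K$, an isomorphism $X_{\Kb}\cong M(\Gamma,D,\xi)$, and a universal bundle $\cE$ with the following properties. Write $E_0:=\cE_{x_0}$.
\begin{enumerate}
\item The sheaves
\[
\Lambda:=\kappa_*\sHom(E_0,E_0),\quad \cM:=\kappa_*\sHom(E_0,\cE),\quad \cM^*:=\kappa_*\sHom(\cE,E_0)
\]
are defined over $K$. So are the line bundle $\cN:=\det\cE\otimes(\det E_0)^{-1}$ on $X$ and the composition, trace and determinant maps.
\item At each closed point of $D$, every nonzero right ideal of the stalk of $\Lambda$ is a power of its radical $\fp$. The generic fibre of $\Lambda$ is a division algebra.
\end{enumerate}
\end{prop}

We use the following facts from \cite[Lemmas~2.3--2.5]{KP}. The group $\Pic(X_{\Kb})$ has a basis of four classes, which generate the nef cone. The Galois group permutes them transitively. The four extremal contractions are the projections to $(\PP^1)^3$. Each is the blow-up of a smooth genus one curve of multidegree $(2,2,2)$.

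\begin{lemma}\label{lem:moduli}
We have $X_{\Kb}\cong M(\Gamma,D,\xi)$ for some $(\Gamma,D,\xi)$.
\end{lemma}

\begin{proof}
Give the lines $\ell_i$ a common weight $w\in(0,\frac12]$. A line subbundle of degree $e$ containing $k$ of them violates stability if $e+w(k-\frac32)\ge\frac12$. The only wall is $w=\frac13$, with $(e,k)=(0,3)$ or $(1,0)$.

For small $w$, the moduli space is $\prod_i\PP(E_{\xi,p_i})$, where $E_\xi$ is the stable rank two bundle on $\Gamma$ with determinant $\xi$. Each $\eta\in\Pic^0\Gamma$ is a subbundle of $E_\xi$ in exactly one way. This defines
\[
\iota:\Pic^0\Gamma\to\prod_i\PP(E_{\xi,p_i}).
\]
The fibre of the $i$-th component over $\ell_i$ consists of the Jordan--H\"older factors of the elementary modification of $E_\xi$ at $\ell_i$. This component is therefore the quotient by the involution
\begin{equation}\label{eq:inv}
\eta\mapsto\xi(-p_i)\otimes\eta^{-1}.
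\end{equation}
These involutions are distinct, so $\iota$ is an embedding. Its image is the locus that becomes unstable at the wall. The two extension spaces at the wall have dimensions $1$ and $2$. By the wall-crossing theorem \cite{BH}, \cite[\S7]{Tha}, the space $M$ is the blow-up of this image. (Compare \cite[Theorem~1.1]{Boo}.)

Now write $X_{\Kb}$ as the blow-up of $(\PP^1)^3$ along an elliptic curve. The three projections of this curve are quotients by involutions $\eta\mapsto c_i-\eta$. The curve is the intersection of two divisors of multidegree $(1,1,1)$. By the Koszul complex, it lies on no divisor of multidegree $(1,1,0)$ or a permutation of this. So the $c_i$ are distinct. Choose $\Gamma$ with this curve as its Jacobian, and choose the $p_i$ with $\xi(-p_i)=c_i$.
\end{proof}

Let $M'=M(\Gamma',D',\xi')$. A \emph{modular pair} consists of an isomorphism $\sigma:(\Gamma',D')\to(\Gamma,D)$ and a class $\eta\in\Pic\tG$ with $\sigma_*\xi'\otimes\eta^2\cong\xi$. It induces the isomorphism $M'\to M$ given by $E\mapsto\sigma_*E\otimes\eta$.

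The \emph{type} $t(\eta)\subset D$ is the set of points at which $\mu_2$ acts nontrivially on $\eta$. It has even cardinality when $\deg\eta$ is an integer. We add types by symmetric difference.

For an even subset $t\subset D$, let $\Theta_t\subset M$ be the locus of bundles with a line subbundle of degree $1$ and type $t$. A modular pair carries $\Theta'_t$ to $\Theta_{\sigma(t)+t(\eta)}$.

\begin{lemma}\label{lem:torelli}
The $\Theta_t$ are the exceptional divisors of the four extremal contractions of $M\cong X_{\Kb}$. Every isomorphism $M'\to M$ is induced by a unique modular pair.
\end{lemma}

\begin{proof}
The exceptional divisor in Lemma~\ref{lem:moduli} is $\Theta_\emptyset$. Every even type is the type of some $\eta$ with $\eta^2\cong\OO$: twist $\OO(\tilde p_i-\tilde p_j)$ by a square root of $\OO(p_j-p_i)$ on $\Gamma$. So automorphisms permute the $\Theta_t$ transitively. For $t\ne\emptyset$, the locus $\Theta_t$ contains bundles with $\kappa_*E\cong E_\xi$, and hence differs from $\Theta_\emptyset$. This proves the first claim.

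Let $\psi:M'\to M$ be an isomorphism. We may assume that $\psi(\Theta'_\emptyset)=\Theta_\emptyset$. Then $\psi$ descends to an isomorphism between the products of lines. It is determined by its restriction $\Pic^0\Gamma'\to\Pic^0\Gamma$, because the components of $\iota$ are surjective.

Write this restriction as $\eta'\mapsto\sigma_*\eta'\otimes\eta$. It matches the involutions \eqref{eq:inv}. After renumbering, this means
\[
\sigma_*(\xi'(-p_i'))\otimes\eta^2\cong\xi(-p_i)\qquad(i=1,2,3).
\]
Thus the class of $\sigma(p_i')-p_i$ does not depend on $i$. Changing $\sigma$ by a translation does not affect $\sigma_*$ in degree zero, so we may assume that $\sigma(p_i')=p_i$. Then $(\sigma,\eta)$ is a modular pair inducing $\psi$.

If a modular pair induces the identity, then $t(\eta)=\emptyset$. Its action on $\Pic^0\Gamma$ shows that $\eta$ is trivial and $\sigma$ is a translation. As $\sigma$ fixes $\xi$, it is the identity.
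\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:passage}]
By Lemma~\ref{lem:torelli}, each $s\in\Gal(\Kb/K)$ acts on $X_{\Kb}=M$ through a unique semilinear modular pair $(\sigma_s,\eta_s)$. By uniqueness, the $\sigma_s$ are descent data for $(\Gamma,D)$.

The universal bundles, taken up to twists by $\Pic\tG$, form a Galois-equivariant torsor under $\Pic(X_{\Kb})$. This is a permutation module, so its first cohomology vanishes. We may therefore choose $\cE$ so that each of its conjugates is a twist of $\cE$ by an element of $\Pic\tG$.

That element is unique by Lemma~\ref{lem:torelli}, and the isomorphism is unique up to a scalar. Restricting to $x_0$ gives a corresponding isomorphism for $E_0$. Both the twist and the scalar cancel in $\Lambda$, $\cM$, $\cM^*$ and $\cN$. This gives canonical descent data and proves (1).

Over $\Kb$, the stalk of $\Lambda$ at $p_i$ is the ring of $2\times2$ matrices that are triangular modulo $p_i$. Its radical $\fp$ is invertible, with $\fp^2=\Lambda(-p_i)$. The quotient by $\fp$ is $\Kb\times\Kb$, with one factor for each character of $\mu_2$. An element $s$ fixing $p_i$ exchanges these factors exactly when $p_i\in t(\eta_s)$.

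Split the four divisors $\Theta_t$ into two pairs, according to whether $p_i\in t$. A transitive subgroup of $\mathfrak S_4$ contains the Klein group or is cyclic of order four. In both cases it has an element exchanging the two pairs. Such an element fixes $p_i$ and has $p_i\in t(\eta_s)$.

Hence $\Lambda/\fp$ is a field at each closed point of $D$. If a right ideal $I$ lies in $\fp^k$ but not in $\fp^{k+1}$, then $I\fp^{-k}$ contains a unit, so $I=\fp^k$. In particular, every nonzero element generates an ideal of full rank. This proves (2).
\end{proof}

By Morita equivalence \cite{CI}, right ideals $I\subset\Lambda_{\Kb}$ correspond to subsheaves $E_I\subset E_0$, via $I=\kappa_*\sHom(E_0,E_I)$. Since $E_0$ is stable and $\deg\Lambda=-3$, we have
\[
h^0(\Lambda)=1,\qquad h^1(\Lambda)=4.
\]
The next lemma relates these objects to the anticanonical height.

\begin{lemma}\label{lem:grr}
Let $f:Y\to X_{\Kb}$ be a morphism from a smooth projective variety. Let $\cE'$ be a twist of $f^*\cE$ by a line bundle on $Y\times\tG$, and put $N:=c_1(\cE')-c_1(E_0)$. Then
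\[
\lambda(\kappa_*\sHom(E_0,\cE'))=\tfrac12f^*K_X+\tfrac12\langle N,N-D\rangle.
\]
The same formula holds for $\kappa_*\sHom(\cE',E_0)$, with $N$ replaced by $-N$.
\end{lemma}

\begin{proof}
For a vector bundle $\cG$ on $Y\times\tG$, the cokernel of $\kappa^*\kappa_*\cG\to\cG$ is the sum of the anti-invariant parts $\cG_i^-$ of $\cG|_{Y\times\tilde p_i}$. As $\Gamma$ has genus one, Grothendieck--Riemann--Roch gives
\[
\lambda(\kappa_*\cG)=p_*\mathrm{ch}_2(\cG)-\tfrac12\sum_ic_1(\cG_i^-).
\]
For $\cG=\sHom(\cE',\cE')$, the sum vanishes. Its direct images are $\OO_Y$ and $f^*T_X\oplus\OO_Y$. Hence
\[
f^*K_X=p_*(4\,\mathrm{ch}_2(\cE')-c_1(\cE')^2).
\]
For $\cG=\cE'\otimes E_0^\vee$, the sum is $\langle N,D\rangle$, and
\[
\mathrm{ch}_2(\cG)=2\,\mathrm{ch}_2(\cE')-\tfrac12c_1(\cE')^2+\tfrac12N^2.
\]
This gives the first formula. Dualizing $\cG$ changes only the sign of the sum.
\end{proof}

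\section{Local densities}\label{sec:densities}

Fix $m\ge1$. Let $Q_m$ be the projective $K$-scheme of right ideals $I\subset\Lambda$ of colength $2m$ such that $E_I$ is balanced. The determinant of $E_I\to E_0$ vanishes on an effective divisor of degree $m$ on $\Gamma$, the \emph{norm} of $I$. This defines
\[
\pi:Q_m\to S_m:=\operatorname{Sym}^m\Gamma.
\]
Let $\cF$ be the rank $m$ bundle on $S_m$ with fibres $\cF_G=H^0(\OO_G)$. Let $\cT$ be the rank $2m$ bundle on $Q_m$ with fibres $\cT_I=H^0(\Lambda/I)$. By Cramer's rule, $\Lambda(-\pi(I))\subset I$. So $\cT$ is a $\pi^*\cF$-module.

Call $I$ \emph{primitive} if $\pi(I)$ is disjoint from $D$ and the map $E_I\to E_0$ vanishes nowhere. Then $\cT_I$ is free of rank two over $\cF_{\pi(I)}$. Let $\Sigma\subset Q_m$ be the reduced closed subscheme of ideals that are not primitive.

\begin{lemma}\label{lem:quot}
The scheme $Q_m$ is smooth of dimension $2m$. The morphism $\pi$ is flat, and smooth outside $\Sigma$. Moreover:
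\begin{enumerate}
\item the fibre over a divisor disjoint from $D$ has rational singularities and meets $\Sigma$ in dimension less than $m$;
\item for every $l\ge0$, the fibres of the map induced by $\pi$ on $l$-jets have dimension at most $m(l+1)$;
\item the natural isomorphism $\cT/\pi^*\cF\to T_{Q_m/S_m}$ outside $\Sigma$ induces an isomorphism $\det\cT\otimes\pi^*\det\cF^{-1}\cong\omega_{Q_m/S_m}^{-1}$ on all of $Q_m$.
\end{enumerate}
\end{lemma}

\begin{proof}
We work over $\Kb$. The map $I\mapsto E_0/E_I$ to the stack of torsion sheaves on $\tG$ is smooth. Indeed, $Q_m$ is open in the vector bundle with fibres $\Hom(E_0,\cdot)$.

Separate the points of the support and choose \'etale coordinates. \'Etale locally on $S_m$, the stack and its map to $S_m$ become a product of the quotients by $\mathrm{GL}_k$, respectively $\mathrm{GL}_k^2$, of the maps
\[
\chi:A\mapsto\det(t-A),\qquad \chi':(A,A')\mapsto\det(t-AA')
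\]
on $k\times k$ matrices. The second occurs at the points of $D$. Away from $D$, primitive ideals correspond to cyclic matrices.

The map $\chi$ is smooth at cyclic matrices. These are dense in every fibre, and the fibres have rational singularities \cite{Kos,Hes}. This gives (1) and the smoothness assertions.

For (2), give the entries $A_{ab}$ and $A'_{ab}$ the weight $(a+b)^2$. In a monomial of an $i\times i$ minor we have $\sum(a+b)\ge i(i+1)$. So its weight is at least $i(i+1)^2$, with equality only for the antidiagonal of the upper left block. The $i$-th coefficients of $\chi$ and $\chi'$ therefore have the lowest weight terms
\[
\pm\prod_{a+b=i+1}A_{ab},\qquad\pm\prod_{a+b=i+1}A_{ab}A'_{ba}.
\]
These monomials are squarefree, and they involve disjoint variables for distinct $i$. The $l$-jets of their common zero scheme thus have codimension $k(l+1)$. By degeneration, the zero fibre of the jet map of $\chi$ or $\chi'$ has at least this codimension. By homogeneity, so does every fibre. This proves (2). Flatness is the case $l=0$.

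For (3), consider the restriction map
\[
\cT_I=\Hom_\Lambda(\Lambda,\Lambda/I)\to\Hom_\Lambda(I,\Lambda/I)=T_IQ_m.
\]
Its image is vertical and its kernel is $\End_\Lambda(\Lambda/I)$. It gives the stated isomorphism wherever $\pi$ is smooth and $\cF_{\pi(I)}=\End_\Lambda(\Lambda/I)$.

These conditions hold outside $\Sigma$. They also hold at the generic points of the divisor where $\pi(I)$ meets $D$. There the factor $\chi'$ has $k=1$, and exactly one of $A$, $A'$ is zero. The remaining locus has codimension at least two, so the isomorphism of line bundles extends.
\end{proof}

Adelic metrics on the canonical bundles define measures on $Q_m(K_v)$ and $S_m(K_v)$. For $G\in S_m(K)$, let $\sigma_v$ be the quotient measure on $Q_G(K_v)$, where $Q_G:=\pi^{-1}(G)\smallsetminus\Sigma$. Let $\delta_v$ be the distance to $\Sigma$.

\begin{lemma}\label{lem:densities}
The following estimates hold uniformly in $G$ and in the places.
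\begin{enumerate}
\item For every $v$, we have $\int_{Q_G(K_v)}\delta_v^\eps\,\mathrm d\sigma_v\ll1$.
\item Let $v$ be good, with $G$ disjoint from $D$ modulo $v$. Then
\[
\sigma_v\{\delta_v=1\}=\prod_z(1+1/\mathrm Nz),
\]
where $z$ runs over the closed points of the reduction of $G$.
\item If all places above a prime number $\ell$ are as in \textup{(2)}, then
\[
\prod_{v\mid\ell}\sigma_v(Q_G(K_v))\le1+C/\ell.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Z\subset Q_m^k$ be the $k$-fold fibre product over $S_m$. By Lemma~\ref{lem:quot}(2), its jet schemes satisfy $\dim J_lZ\le m(k+1)(l+1)$. Musta\c t\u a's formula \cite{Mus} for the log canonical threshold gives
\[
\operatorname{lct}(Q_m^k,Z)=2mk-\sup_l\frac{\dim J_lZ}{l+1}\ge m(k-1).
\]
Let $0<s<m(k-1)$. Computing on a log resolution shows that the $(-s)$-th power of the distance to $Z$ has bounded integral over $Q_m^k(K_v)$. The bound is uniform in $v$, since the resolution has good reduction at almost all places.

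Any $k$ points whose images lie within $\delta'$ of $G$ give a point within $O(\delta')$ of $Z$. Taking $k$ large, we obtain for every $\eta>0$
\begin{equation}\label{eq:tube}
\operatorname{meas}\{I\in Q_m(K_v)\mid\operatorname{dist}_v(\pi(I),G)\le\delta'\}\ll_\eta\delta'^{\,m-\eta}.
\end{equation}

The ideal of maximal minors of $\mathrm d\pi$ contains a power of the ideal of $\Sigma$. So some minor is $\gg\delta^a$ wherever $\delta_v\ge\delta$, with $a$ fixed. Put $\delta'=c\delta^{2a+1}$ for a small constant $c$. If $v$ is good and $\delta\le q_v^{-1}$, we may take $c=1$.

By Hensel's lemma or the inverse function theorem, the part $\{\delta_v\ge\delta\}$ of the fibre deforms, with comparable measure, into every fibre within distance $\delta'$. Thus \eqref{eq:tube} gives
\[
\sigma_v\{\delta_v\ge\delta\}\ll_\eta\delta^{-(2a+1)\eta}.
\]
For good $v$ and $\delta=1$, the same bound follows by counting points modulo $v$. Summing over a geometric progression of values of $\delta$ proves (1).

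In (2), the algebra $\Lambda|_G$ splits modulo $v$. The primitive points of the fibre modulo $v$ then form the projective line over the reduction of $\cF_G$. There are $q_v^m\prod_z(1+1/\mathrm Nz)$ of them, and they are smooth. This proves (2). By Lemma~\ref{lem:quot}(1), the whole fibre has $q_v^m(1+O(1/q_v))$ points modulo $v$.

For (3) we use \cite[Theorem~A]{CGH}. It concerns a dominant morphism of $\ZZ$-schemes of finite type. Over $\QQ$, source and target must be smooth and geometrically irreducible, and the morphism must be flat with fibres having rational singularities. Let $e$ be the relative dimension. The theorem states that $\ell^{-ke}$ times the size of a fibre modulo $\ell^k$ differs by $O(1/\ell)$ from $\ell^{-e}$ times its size modulo $\ell$. This is uniform in $\ell$, $k$ and the fibre.

Apply it to the Weil restriction to $\QQ$ of $\pi$ over $\operatorname{Sym}^m(\Gamma\smallsetminus D)$. The source is geometrically irreducible, because $\pi$ is flat with geometric generic fibre $(\PP^1)^m$. The measure of the smooth part of a fibre is at most the lower limit of the normalized counts as $k\to\infty$. This proves (3).
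\end{proof}

\section{The first summation}\label{sec:first}

We count ideals of given norm. Heights on $Q_m$ and $S_m$ refer to fixed ample line bundles.

\begin{prop}\label{prop:first}
Let $G\in S_m(K)$, $1\le R\le B^C$ and $\Delta>0$. Let $\cP$ be the set of all $I\in Q_G(K)$ with
\[
H(I)\le B^C,\qquad\mu_{\max}(\cT_I)\le R,\qquad\vol(\cT_I)\le\Delta.
\]
Then
\[
|\cP|\ll\frac{B^\eps R^{2m}\Delta}{\vol(\cF_G)}.
\]
\end{prop}

\subsection{Proof of Proposition~\ref{prop:first}}
We may assume that $\cP\ne\emptyset$. Then $G$ is disjoint from $D$ and $H(G)\le B^C$. Put $F:=\cF_G$, and let $W$ be the module $\cT_I$ for one $I\in\cP$.

The Azumaya algebra $\Lambda|_G$ acts on $W\cong F^2$ as its full endomorphism ring. Over any extension field of $K$, every $\Lambda|_G$-module that is free of rank two is therefore isomorphic to $W$. Let $W^\circ\subset W$ be the variety of generators. Taking annihilators identifies $Q_G$ with $W^\circ/F^\times$, on points over $K$ and over each $K_v$. We write $[w]$ for the annihilator of $w$.

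Each $w\in W^\circ(K_v)$ gives an isomorphism $\cT_{[w]}\to W\otimes K_v$ with $1\mapsto w$. Let $\fB_v(w)$ be the image of the unit ball. Then $\fB_v(aw)=a\fB_v(w)$ for $a\in(F\otimes K_v)^\times$. On $W^\circ(\Ad_K)$, consider the $\Ad_F^\times$-invariant measure
\[
\mathrm d\nu(w):=\frac{\mathrm dw}{\vol\fB(w)}.
\]
Here $\mathrm dw$ is the Tamagawa measure and $\fB(w):=\prod_v\fB_v(w_v)$.

We now attach a neighbourhood to each $w$. Let $\cT^\circ$ be the open set of pairs $(I,e)$ in the total space of $\cT$ such that $e$ generates $\Lambda/I$. It has two smooth maps to $Q_m$, given by $I$ and by the annihilator of $e$. The two pullbacks of $\cT$ are canonically isomorphic, and the two preimages of $\Sigma$ coincide.

For good $v$ and $I\in Q_m(K_v)$, take the set of all $\OO_v$-points of $\cT^\circ$ over $I$. For the other $v$, take a closed ball of small fixed radius around $1\in\cT_I$. As $Q_m(K_v)$ is compact, the radius can be chosen so that all these balls lie in one compact subset of $\cT^\circ(K_v)$.

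Transporting these sets to $W$ gives neighbourhoods $U_v(w)$, with $U_v(aw)=aU_v(w)$. For $w'\in U_v(w)$, the balls $\fB_v(w')$ and $\fB_v(w)$ are comparable, and $\delta_v([w'])\asymp\delta_v([w])$. Both comparisons are equalities for good $v$. Put
\[
U(w):=\prod_vU_v(w),\qquad\Omega:=\bigcup_{w\in W^\circ(K),\ [w]\in\cP}U(w).
\]
The proposition follows from the next two lemmas.

\begin{lemma}\label{lem:packing}
We have $|\cP|\ll B^\eps R^{2m}\Delta\cdot\nu(F^\times\backslash\Omega)$.
\end{lemma}

\begin{proof}
Let $[w]\in\cP$. For good $v$, the local factor of $\nu(U(w))$ is the proportion of generators in the reduction of $\cT_{[w]}$. It is at least $(1-q_v^{-2})^m$ if $\delta_v([w])=1$. It is always at least the proportion of units in the reduction of $\Lambda|_G$, hence at least $(1-q_v^{-1})^{4m}$.

By \eqref{eq:liouville}, the product of the $q_v$ over the good places with $\delta_v([w])<1$ is at most $B^C$. The places that are not good contribute $\gg1$. Therefore $\nu(U(w))\gg B^{-\eps}$.

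Now fix $w'\in\Omega$. The adelic space $(W,\fB(w'))$ is comparable to $\cT_I$ for some $I\in\cP$. If $w'\in U(w)$, then $w$ lies in a bounded dilate of $\fB(w')$, because the section $1$ of $\cT$ is bounded. By Lemma~\ref{lem:gon}(3), there are $\ll R^{2m}\Delta$ such $w\in W$. Unfolding gives
\[
\sum_{[w]\in\cP}\nu(U(w))\ll R^{2m}\Delta\cdot\nu(F^\times\backslash\Omega).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:volume}
We have $\nu(F^\times\backslash\Omega)\ll B^\eps/\vol(\cF_G)$.
\end{lemma}

\begin{proof}
Let $e_i$ be the primitive idempotents of $F$, and let $F_i$ be the residue field of $e_iF$. Let $L_v\ge1$ be the Euler factor above $v$ of $\prod_i\zeta_{F_i}(s)$ at $s=1$. By Lemma~\ref{lem:quot}(3), up to a bounded factor, $\nu$ is the product of the measures
\[
\prod_vL_v^{-1}\sigma_v\quad\text{on }Q_G(\Ad_K),\qquad
\frac1{\vol(\cF_G)}\prod_vL_v\frac{\mathrm da_v}{|a_v|}\quad\text{on the fibres }\Ad_F^\times.
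\]
Here $\prod_v\mathrm da_v$ is the Tamagawa measure on $\Ad_F$.

We first bound the fibres. The summands of $G$ have height at most $B^C$. The idempotent attached to a sum of two disjoint divisors is a regular section of $\cF$ on the variety of such pairs. Hence $H(e_i)\le B^C$.

Let $w'\in\Omega$. By Lemma~\ref{lem:gon}(1), both $\mu_{\min}$ and $\mu_{\max}$ of $(W,\fB(w'))$ lie in $[B^{-C},B^C]$. Multiplication $\pi^*\cF\otimes\cT\to\cT$ is bounded. So applying $e_i$ to a short basis shows the same for the subspace $e_iW$. Hence $\vol(e_iW)\in[B^{-C},B^C]$.

Replacing $w'$ by $aw'$ multiplies this volume by $|e_ia|^2$. If $aw'\in\Omega$, we therefore have $\log|e_ia|\ll\log B$ for every $i$. The set of such $a$ in $F^\times\backslash\Ad_F^\times$ has measure
\[
\ll\frac{(\log B)^m}{\vol(\cF_G)}\prod_i\operatorname*{Res}_{s=1}\zeta_{F_i}(s)\ll\frac{(\log B)^C}{\vol(\cF_G)}.
\]
Here we used Tate's volume formula, the fact that the unipotent part of $F^\times$ has Tamagawa number one, and Landau's bound for the residues. Note that the discriminants of the $F_i$ are at most $B^C$ in absolute value.

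It remains to bound the measure of the image of $\Omega$ in $Q_G(\Ad_K)$. On this image, $\prod_v\delta_v\ge B^{-C}$ by \eqref{eq:liouville}.

Call a prime number $\ell$ exceptional if some $v\mid\ell$ is not good, or if $G$ meets $D$ modulo some $v\mid\ell$. There are $O(\log B/\log\log B)$ exceptional primes. By Lemma~\ref{lem:densities}(1), the places above them and the infinite places contribute at most
\[
B^{C\eps}\prod_v\int\delta_v^\eps\,\mathrm d\sigma_v\ll B^{(C+1)\eps}.
\]
By Lemma~\ref{lem:densities}(3), the other primes $\ell\le B^C$ contribute $\ll(\log B)^C$.

Finally, let $v\mid\ell$ with $\ell>B^C$, where $C$ is large. Then $\delta_v=1$ on the image of $\Omega$, and $G_{\mathrm{red}}$ remains reduced modulo $v$. So the points $z$ in Lemma~\ref{lem:densities}(2) correspond to the primes of the $F_i$ above $v$. The local factor is $\prod_z(1-\mathrm Nz^{-2})\le1$. Since $\eps$ is arbitrary, the lemma follows.
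\end{proof}

\section{Ideals of small norm}\label{sec:reduction}

We now attach to each rational point an ideal to which Proposition~\ref{prop:first} applies. We regard $\Lambda$ itself as a primitive ideal, with $m=0$.

\begin{prop}\label{prop:reduction}
Fix $J\ge1$, and let $x\in X(K)$ with $H(x)\le B$. There are an integer $j\in[J,2J)$, a $K$-rational divisor $g\in|2jD|$ of degree $n:=6j$, a primitive ideal $I\in Q_m(K)$ with $\pi(I)\le g$, and a real number $\gamma\gg1$, such that:
\begin{enumerate}
\item $E_I$ is a twist of $\cE_x$ by a line bundle on $\tG$;
\item $\gamma H(g)\ll B^{1/(2n-3)}$, where $H(g)$ is the Weil height on $|2jD|\cong\PP^{n-1}$.
\end{enumerate}
If $m\ge1$, then moreover:
\begin{enumerate}
\item[(3)] $H(I)\ll B^C$ and $\mu_{\max}(\cT_I)\ll B^{5/J^2}$;
\item[(4)] $\vol(\cT_I)\ll B^{1/2}\gamma^{m+3}\vol(\cF_{\pi(I)})$.
\end{enumerate}
\end{prop}

\subsection{Proof of Proposition~\ref{prop:reduction}}
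For $j\ge1$, stability and Serre duality give $H^1(\cM^*_x(jD))=0$ at every geometric point $x$. So
\[
V_j:=p_*\cM^*(jD)
\]
is a vector bundle on $X$ of rank $r_j=12j-3$. Lemma~\ref{lem:grr} gives $\det V_j=\frac12K_X-\frac12r_j\cN$. Put
\[
\mu_j:=\mu_{\min}(V_{j,x})H_\cN(x)^{-1/2}.
\]

A nonzero $\varphi\in V_{j,x}$ is a homomorphism $\cM_x(-jD)\to\Lambda$. It is injective by Proposition~\ref{prop:passage}(2). So its determinant is a nonzero element of $H^0(\OO(2jD))\otimes\cN_x^{-1}$. This element has height $\ll H(\varphi)^2$ and $\gg H_\cN(x)$. Together with Lemma~\ref{lem:gon}(1), this shows
\begin{equation}\label{eq:mu}
1\ll\mu_j^2\ll B^{1/r_j}.
\end{equation}
The product of the ratios $\mu_j/\mu_{j+1}$ over $J\le j<2J$ is therefore $\ll B^{1/J}$. Choose $j$ in this range with
\begin{equation}\label{eq:pigeon}
\mu_j\ll B^{1/J^2}\mu_{j+1},
\end{equation}
and choose a nonzero $\varphi\in V_{j,x}$ of least height.

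By Proposition~\ref{prop:passage}(2), the image of $\varphi$ has the form $I\fa(-Z)$. Here $I$ is primitive, $Z$ is an effective divisor on $\Gamma$, and $\fa$ is the product of the radicals at the points of a divisor $A\le D$. All of these are defined over $K$. The divisor of $\det\varphi$ is
\[
g=\pi(I)+2Z+A.
\]
We have $E_I\cong\cE_x(\tilde A+Z-jD)$, with $\tilde A:=\frac12\kappa^*A$. This proves (1).

There are finitely many possibilities for $j$, $A$ and $e:=\deg Z$, so we fix them. Let $\PP(V_j)$ be the bundle of lines in $V_j$. Let
\[
Y\subset\PP(V_j)\times S_e\times Q_m
\]
be the reduced closure of the locus where $\varphi$ has image $I\fa(-Z)$. Our data define a point $y\in Y(K)$. Let $\cI$ be the universal ideal on $Y\times\Gamma$, and let $G$ be its norm. Factoring through $\cI\fa(-Z)$ is a closed condition, so on all of $Y\times\Gamma$ we have a homomorphism
\[
\Phi:\cM':=\cM\fa^{-1}(Z-jD)\otimes\OO_{\PP(V_j)}(-1)\longrightarrow\cI.
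\]

Consider the determinant of the corresponding map of rank two bundles. It is a section of a line bundle that is trivial on a dense set of fibres, hence on all fibres. By the seesaw principle, it defines an effective Cartier divisor $\Xi$ on $Y$. The map $\Phi$ is an isomorphism exactly outside $\Xi$. In particular, $y\notin\Xi$ and
\[
\gamma:=H_\Xi(y)\gg1.
\]

On $Y\times\Gamma$, the divisor of $\det\varphi$ is $G+2Z+A+\Xi$. Its horizontal part defines a morphism $g:Y\to|2jD|$ with
\[
\OO_{\PP(V_j)}(2)\otimes\cN^{-1}\cong g^*\OO(1)\otimes\OO(\Xi).
\]
Hence $\gamma H(g)\asymp\mu_j^2$, and (2) follows from \eqref{eq:mu}.

The projection $Y\to\PP(V_j)$ is injective on the open set where $\Phi$ is an isomorphism and $I$ is primitive. Since $H(x)\le B$ and $H(\varphi)\ll B^C$, this gives $H(I)\ll B^C$. From now on, let $m\ge1$. Two lemmas complete the proof.

\begin{lemma}\label{lem:round}
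We have $\mu_{\max}(\cT_I)\ll B^{5/J^2}$.
\end{lemma}

\begin{proof}
No fibre of $\cM'$ has a nonzero global section, by stability. The same holds for $\cI$, since $H^0(\Lambda)=K$. So $\cH':=R^1p_*\cM'$ and $\cH:=R^1p_*\cI$ are vector bundles on $Y$.

Serre duality on $\tG$ identifies the dual of $\cH'$ with the direct image of
\[
\sHom(\cE,E_0)(jD+\tilde D-\tilde A-Z)\otimes\OO(1).
\]
We obtain a morphism $\cH'^\vee\to V_{j+1}\otimes\OO(1)$ that is injective on every fibre. It is defined over $K$, since the duality is given by the trace. Therefore, by \eqref{eq:pigeon},
\[
\mu_{\min}(\cH_y'^\vee)\gg\frac{\mu_{\min}(V_{j+1,x})}{H(\varphi)}=\frac{\mu_{j+1}}{\mu_j}\gg B^{-1/J^2}.
\]
Lemma~\ref{lem:gon}(2) gives $\mu_{\max}(\cH'_y)\ll B^{1/J^2}$. The morphism $\cH'\to\cH$ induced by $\Phi$ is bijective at $y$, so the same bound holds for $\cH_y$. Now apply Lemma~\ref{lem:kernel}, with $s=4$, to
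\[
0\to\OO_Y\to\cT\to\cH\to H^1(\Lambda)\otimes\OO_Y\to0.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:height}
We have $\vol(\cT_I)\ll H(x)^{1/2}\gamma^{m+3}\vol(\cF_{\pi(I)})$.
\end{lemma}

\begin{proof}
This is an inequality between Weil heights. So we may pass to $\Kb$ and replace $Y$ by a resolution of one of its components.

We have $\det\cT=-\lambda(\cI)$ and $\det\cF=-\frac12\langle G,G\rangle$. Lemma~\ref{lem:grr} applies to $\cM'$ with $N=-G-\Xi$, and gives
\[
\lambda(\cM')=\tfrac12K_X-\det\cF+(m+\tfrac32)\Xi+\tfrac12\langle G,D\rangle.
\]
The map $\Phi$ yields $\lambda(\cI)=\lambda(\cM')+\Psi$ for a divisor $\Psi$ supported on $\Xi$. We claim that
\begin{equation}\label{eq:psi}
\Psi\ge-(2m+4)\Xi.
\end{equation}

Localize $Y$ at the generic point of a component of $\Xi$ of multiplicity $k$, and let $\varpi$ be a uniformizer. The multiplicity of $\Psi$ is the Euler characteristic $\chi(\cI/\cM')$, computed with lengths. The sheaf $\cI/\cM'$ is killed by $\varpi^k$ and has length $2k$ at the generic point of the closed fibre.

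Let $\cG$ be the image of $\Lambda(-G)\subset\cI$ in $\cI/\cM'$. The quotient by $\cG$ is supported on the intersection of $G$ with the closed fibre, which is finite. So $\chi(\cI/\cM')\ge\chi(\cG)$.

The $\varpi$-adic filtration of $\cG(G)$ has at most $k$ nonzero graded pieces. Each is a quotient of $\Lambda$ on the closed fibre, and so has $h^1\le4$. Their ranks add up to $2k$, and $G$ has degree $m$. Hence $\chi(\cG)\ge-4k-2mk$, which proves \eqref{eq:psi}.

Combining these formulas gives
\[
-\tfrac12K_X+(m+3)\Xi-(\det\cT-\det\cF)=\Psi+(2m+\tfrac92)\Xi+\tfrac12\langle G,D\rangle.
\]
The right-hand side is effective. It is supported on $\Xi$ and on the locus where $G$ meets $D$. The point $y$ lies on neither, so the height attached to this divisor is $\gg1$ at $y$.
\end{proof}

\section{The second summation}\label{sec:second}

\subsection{Proof of Theorem~\ref{thm:main}}
We may assume that $X(K)\ne\emptyset$. Fix $J$, and apply Proposition~\ref{prop:reduction} to every point of height at most $B$.

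By part (1), the ideal $I$ determines $\cE_x$ up to a twist. Since $\det\cE_x$ is fixed, the twist is determined up to the finite group $(\Pic\tG)[2]$. So it suffices to count the ideals, and we may assume that $m\ge1$.

Fix $j$ and $m$, put $T:=B^{1/(2n-3)}$, and restrict $\gamma$ to a dyadic interval. There are $O(\log B)$ such choices, since $1\ll\gamma\ll T$. By Schanuel's theorem \cite{Sch}, there are $\ll(T/\gamma)^n$ possible divisors $g$. Each contains $O(1)$ divisors $\pi(I)$. For each of these, Proposition~\ref{prop:first} bounds the number of ideals by
\[
\ll B^{\eps+10m/J^2+1/2}\gamma^{m+3}.
\]
As $m\le n$, we have $(T/\gamma)^n\gamma^{m+3}\ll T^{n+3}$. Since $6J\le n<12J$, we also have
\[
\frac{n+3}{2n-3}\le\frac12+\frac1J,\qquad\frac{10m}{J^2}\le\frac{120}J.
\]
Therefore
\[
N_{X(K),H}(B)\ll B^{1+121/J+2\eps}.
\]
The theorem follows on taking $J$ large. \qed

\subsection{Proof of Corollary~\ref{cor:norm}}
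Let $X$ be the closure of the given hypersurface in the Weil restriction of $\PP^1_L$ to $K$. Over $\Kb$, it is the divisor of multidegree $(1,1,1,1)$ with affine equation
\[
z_1z_2z_3z_4+b_1z_1+\dots+b_4z_4+a=0,
\]
where the $b_i\ne0$ are the conjugates of $b$.

At an affine singular point, $P:=z_1z_2z_3z_4$ is nonzero and $b_iz_i=-P$ for all $i$. This gives $a=3P$ and $P^3=N_{L/K}(b)$, which is excluded.

Suppose that exactly $z_1,\dots,z_k$ are infinite, and use the coordinates $u_i=1/z_i$ for $i\le k$. For $k=1,2,3$, the derivative with respect to $z_2$, $u_1$, $z_4$, respectively, is nonzero. The point with $k=4$ does not lie on $X$.

So $X$ is smooth. It has Picard rank one, because the Galois group permutes the four factors transitively. Finally, $-K_X$ is the restriction of $\OO(1,1,1,1)$, so $H_L$ is an anticanonical height. Theorem~\ref{thm:main} applies. \qed

\end{document}
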